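# On return probabilities on polycyclic groups and exponential functionals of Brownian motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study symmetric random walks with finite second moment on virtually polycyclic groups of exponential growth. We prove that the logarithm of the return probability, divided by the cube root of time, converges. We identify the limit through a Dirichlet eigenvalue problem for polytopes, and compute it in several examples. We also find the exact constants for the bottom of the spectral distribution and for the $L^2$-isoperimetric profile. The main tool is a conditionally Gaussian representation whose clocks are exponential functionals of Brownian motion. The same results hold for sub-Laplacians on simply connected unimodular solvable Lie groups of exponential growth.

*Keywords:* Brownian motion; exponential functional; polycyclic group; return probability

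## 1. Introduction

The decay of the return probability $p_{2n}$ of a symmetric random walk is one of the basic links between probability and the geometry of groups. A polycyclic group has either polynomial or exponential growth, and in the second case $-\log p_{2n}$ is of order $n^{1/3}$. The upper bound on $p_{2n}$ is due to Varopoulos [23] (see also [14]). The lower bound is due to Alexopoulos [1], and Hebisch [13] treated Lie groups. A geometric proof was given in [6], steps with finite second moment are covered by [17], and the spectral distribution was estimated in [3]. These results rest on Nash inequalities, Følner sets or comparison of Dirichlet forms, and each loses a constant factor in the exponent. Exact constants are known for lamplighter groups, where the problem reduces to the range of a random walk [8, 18] or to an explicit computation [2, 20]. As far as we know, the convergence of $n^{-1/3}\log p_{2n}$ has not been established for any polycyclic group of exponential growth, even $\mathbb Z^2\rtimes\mathbb Z$.

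We prove this convergence for all such groups and find the limit (Theorem 2.8). Our starting point is the method of Jakubowski and Wiśniewolski [15], which develops Bougerol's identity $\sinh B_t\overset{\rm law}{=}W_{A_t}$, $A_t=\int_0^te^{2B_s}ds$ [4]. They express a hyperbolic Bessel process through an independent Euclidean process, run with an exponential functional as its clock. On a solvable Lie group we construct a process of this kind, with one clock for each weight of the group. We bound its conditional density, taking into account the extra spreading caused by commutators. We then compare it with the random walk on a lattice, losing only a factor arbitrarily close to one. The limit turns out to depend on the step distribution only through a covariance matrix. For $\mathbb Z^d\rtimes_A\mathbb Z$ it is expressed by the Mahler measure of $A$. In the last part we treat heat kernels on Lie groups.

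Several ingredients are borrowed. Conditioning on the abelian part of the motion is central in the work of Varopoulos on Lie groups [24], and a related heat kernel formula is used in [16]. Our volume exponent is a weighted form of the Bass–Guivarc'h formula [12]. The comparison of spectra by von Neumann traces follows Gromov and Shubin [10]. The use of reduced cohomology and induction for polycyclic groups comes from Shalom [22], and Proposition 2.5 is a weak form of a theorem of Delorme [7].

## 2. Return probabilities in discrete time

Let $\Gamma$ be a virtually polycyclic group of exponential growth. Let $\mu$ be a symmetric probability measure whose support generates $\Gamma$, with finite second moment for the word length. Put
$$Pf(x)=\sum_s\mu(s)f(xs),\qquad \mathcal E(f)=\langle f,(I-P)f\rangle,\qquad p_n=\mu^{*n}(e).$$
Let $E_\lambda$ be the spectral projection of $I-P$ on $[0,\lambda]$, and let $\mathcal N(\lambda)=\langle E_\lambda\delta_e,\delta_e\rangle$. The $L^2$-isoperimetric profile is
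$$\Lambda(v)=\inf\{\mathcal E(f)/\|f\|^2:\ 0<|\operatorname{supp}f|\le v\}.$$
Functions and Hilbert spaces are real. The letters $c,C$ denote positive constants which may change from line to line.

We begin with a version of a classical embedding theorem.

**Proposition 2.1.** *Some subgroup $\Gamma_0$ of finite index in $\Gamma$ is a cocompact lattice in a simply connected solvable Lie group $G$, in such a way that every homomorphism $\Gamma_0\to\mathbb R$ extends uniquely to a continuous homomorphism $G\to\mathbb R$.*

*Proof.* By the Auslander–Swan theorem [21, Chapter 5], $\Gamma$ embeds in some $GL_m(\mathbb Z)$. Take a solvable subgroup $\Gamma_0$ of finite index whose Zariski closure $\mathbf G$ is connected. Passing to a further subgroup of finite index does not change $\mathbf G$.

The group $[\mathbf G,\mathbf G]$ is unipotent and is the Zariski closure of $[\Gamma_0,\Gamma_0]$. Hence $[\Gamma_0,\Gamma_0]$ is a cocompact lattice in its group $N$ of real points [19, Theorem 2.1]. It follows that the image of $\Gamma_0$ in the abelian Lie group $\mathbf G(\mathbb R)/N$ is discrete. After shrinking $\Gamma_0$, this image is torsion free and lies in the identity component. It is then a lattice in a closed subgroup isomorphic to $\mathbb R^k$.

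Let $G$ be the preimage of that subgroup. It is simply connected and solvable, and $\Gamma_0$ is cocompact in it. Since $[\Gamma_0,\Gamma_0]$ has finite index in $\Gamma_0\cap N$, every homomorphism $\Gamma_0\to\mathbb R$ factors through the lattice in $\mathbb R^k$, and so extends. Uniqueness follows from cocompactness. ∎

Fix such $\Gamma_0$ and $G$, and put $q=[\Gamma:\Gamma_0]$. The group $G$ is unimodular, and we normalize its Haar measure so that $\Gamma_0\backslash G$ has volume $q$. We identify homomorphisms $G\to\mathbb R$ with their differentials. We write $\pi(g)F(x)=F(xg)$ and $\pi(\nu)=\int\pi(g)\,\nu(dg)$.

Let $N=[G,G]$, with Lie algebra $\mathfrak n$ of dimension $d$. Thus $N$ is nilpotent and $G/N\cong\mathbb R^k$. Let $\mathfrak h$ be a Cartan subalgebra of the Lie algebra $\mathfrak g$ of $G$, and let $H$ be the corresponding connected subgroup. Then $H$ is nilpotent, $\mathfrak g=\mathfrak n+\mathfrak h$ and $G=NH$.

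Grouping the generalized weight spaces of $\mathfrak h$ by the real parts of their weights, we obtain
$$\mathfrak n=\bigoplus_{\alpha\in\Phi}\mathfrak n_\alpha,\qquad [\mathfrak n_\alpha,\mathfrak n_\beta]\subset\mathfrak n_{\alpha+\beta},\qquad d_\alpha=\dim\mathfrak n_\alpha>0 .$$
We choose a scalar product which makes this sum orthogonal. By Lie's theorem each $\alpha$ extends to a homomorphism $G\to\mathbb R$, and
$$\big\|\big(e^{-\alpha(h)}\operatorname{Ad}(h)|_{\mathfrak n_\alpha}\big)^{\pm1}\big\|\le C(1+|h|)^d,\qquad h\in H, \tag{2.1}$$
where $|h|$ is a left-invariant Riemannian length on $H$. Unimodularity gives $\sum d_\alpha\alpha=0$. Exponential growth gives $\Phi\ne\{0\}$ [12]. Let $\mathfrak a$ be the dual of the span of $\Phi$, and define $u:G\to\mathfrak a$ by $\alpha(u(g))=\alpha(g)$.

Next we define a covariance. For a homomorphism $\varphi:\Gamma_0\to\mathbb R$ let
$$\sigma^2(\varphi)=\min_F\ \frac1q\sum_{x\in\Gamma_0\backslash\Gamma}\sum_s\mu(s)\big(F(xs)-F(x)\big)^2, \tag{2.2}$$
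where $F:\Gamma\to\mathbb R$ satisfies $F(\gamma x)=\varphi(\gamma)+F(x)$ for $\gamma\in\Gamma_0$. This is a positive definite quadratic form. The minimizers are the admissible functions with $PF=F$. In particular, $\sigma^2(\varphi)=\sum\mu(s)\varphi(s)^2$ when $\varphi$ is a homomorphism of all of $\Gamma$.

Let $B$ denote a Brownian motion in $\mathfrak a$ with $\mathbb E\,\varphi(B_1)^2=\sigma^2(\varphi)$ for $\varphi$ in the span of $\Phi$. For a bounded open convex set $\Omega\subset\mathfrak a$, let $\lambda_1(\Omega)>0$ be the principal Dirichlet eigenvalue of $B$ in $\Omega$.

Finally we define a volume exponent. By a *commutator* we mean an expression $[Z_1,[Z_2,\dots,Z_m]\dots]$ with $m\ge1$ and $Z_i\in\mathfrak n_{\alpha_i}$. Given $\ell\in\mathbb R^\Phi$, its *degree* is $\ell_{\alpha_1}+\dots+\ell_{\alpha_m}$. Let $V(\ell)$ be the largest sum of degrees of a basis of $\mathfrak n$ consisting of commutators. For a bounded set $\Omega\subset\mathfrak a$ put $V(\Omega)=V\big((\sup_\Omega\alpha)_{\alpha\in\Phi}\big)$. The constant in all our results is
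$$\kappa=\inf_\Omega V(\Omega)\sqrt{\lambda_1(\Omega)}, \tag{2.3}$$
where $\Omega$ runs over nonempty bounded open convex sets.

The function $V$ is a maximum of finitely many linear forms with nonnegative coefficients. Increasing every $\ell_\alpha$ by $\eta$ increases $V$ by at most $d^2\eta$. A basis of commutators has exactly $d_\alpha$ elements in $\mathfrak n_\alpha$. Hence $V$ is unchanged when $\ell_\alpha$ is replaced by $\ell_\alpha+\alpha(x)$ for a fixed $x\in\mathfrak a$. Moreover,
$$V(\Omega)\ge\sum_\alpha d_\alpha\sup_\Omega\alpha\ge\frac12\sup_{x,y\in\Omega}\sum_\alpha d_\alpha|\alpha(x-y)|\ge c\operatorname{diam}\Omega . \tag{2.4}$$
Thus $0<\kappa<\infty$. In (2.3) it is enough to consider the polytopes $\{\alpha<\ell_\alpha\text{ for all }\alpha\ne0\}$.

For $w\in(0,\infty)^\Phi$, let $\mathfrak f_r$ be the span of the commutators of $w$-degree at least $r$. Then $[\mathfrak f_r,\mathfrak f_{r'}]\subset\mathfrak f_{r+r'}$. Choosing commutators in decreasing order of degree, we get a basis $e_1,\dots,e_d$ with degrees $r_1,\dots,r_d$ such that
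$$\mathfrak f_r=\operatorname{span}\{e_i:r_i\ge r\},\qquad V(w)=r_1+\dots+r_d. \tag{2.5}$$

We now introduce the auxiliary process. Choose $Y_1,\dots,Y_k\in\mathfrak h$ such that
$$\sum_j\varphi(Y_j)^2=\sigma^2(\varphi)\quad\text{for every continuous homomorphism }\varphi:G\to\mathbb R. \tag{2.6}$$
Let $Q=\mathbb E\,\pi(\exp v)$, where $v$ is a standard Gaussian vector in $\mathfrak n$. For $\varepsilon>0$, let $g_t$ be the process on $G$ which starts at $e$ and has generator $\frac12\sum Y_j^2+\varepsilon(Q-I)$. It is symmetric, with Dirichlet form
$$\mathcal E_\varepsilon(F)=\frac12\sum_j\|Y_jF\|^2+\varepsilon\langle F,(I-Q)F\rangle .$$

**Theorem 2.2.** *Let $h_t$ be the diffusion on $H$ with generator $\frac12\sum Y_j^2$, started at $e$. Let $\tau_1<\tau_2<\cdots$ be a Poisson process of rate $\varepsilon$, and let $v_1,v_2,\dots$ be standard Gaussian vectors in $\mathfrak n$, all independent. Then $B_t=u(h_t)$ is a Brownian motion with covariance $\sigma^2$, and we may take*
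$$g_t=n_th_t,\qquad n_t=\prod_{\tau_i\le t}\exp\big(\operatorname{Ad}(h_{\tau_i})v_i\big). \tag{2.7}$$
*Given $h$ and $(\tau_i)$ with $\tau_1\le t$, the variable $n_t$ has a density bounded by*
$$\exp\Big(-\sum_\alpha d_\alpha\max_{\tau_i\le t}\alpha(B_{\tau_i})\Big). \tag{2.8}$$

*Proof.* Between the times $\tau_i$ the process is multiplied on the right by the increments of $h$. At $\tau_i$ it is multiplied by $\exp v_i$. This gives (2.7), and (2.6) gives the law of $B$.

For each $\alpha$, choose an index $i$ attaining the maximum in (2.8), and let $z_\alpha$ be the $\mathfrak n_\alpha$-component of $\operatorname{Ad}(h_{\tau_i})v_i$. Condition on all the other components of all the $v_i$. Since $\det\operatorname{Ad}(h)|_{\mathfrak n_\alpha}=e^{d_\alpha\alpha(h)}$, the Gaussian vector $z=\sum z_\alpha$ has a density bounded by (2.8).

Every term of the lower central series of $\mathfrak n$ is the sum of its intersections with the $\mathfrak n_\alpha$. Adding to $z$ an element of one term therefore changes $\log n_t$ by the same element, modulo the next term. So the map $z\mapsto\log n_t$ is triangular with unit diagonal. It preserves Lebesgue measure, which is the Haar measure of $N$. ∎

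Suppose that $N$ is abelian and that $H$ acts on each $\mathfrak n_\alpha$ by similarities. Then (2.7) says that the components of $n_t$ are independent Brownian motions read at the times $\sum_{\tau_i\le t}e^{2\alpha(B_{\tau_i})}$. This is the representation $W_{A_t}$ of [4, 15], with the integral sampled at Poisson times.

If $N$ is not abelian, (2.8) is not sharp, because repeated visits to high levels of different weights produce commutators. The next proposition measures this effect. Let $\alpha_1,\dots,\alpha_D$ be a list of the elements of $\Phi$, repeated $d$ times.

**Proposition 2.3.** *Fix $w\in(0,\infty)^\Phi$ and $\eta>0$. Let $z_j\in\mathfrak n_{\alpha_j}$ be independent Gaussian vectors with covariances at least $e^{2L(w_{\alpha_j}-\eta)}I$. Let $a_j\in N$ and $c_j\in\mathfrak n$ be arbitrary. Then the law of*
$$a_0\exp(c_1+z_1)\,a_1\cdots\exp(c_D+z_D)\,a_D$$
*is the sum of a positive measure with density at most $\exp\big(-L(V(w)-(d^2+1)\eta)\big)$ and a positive measure whose mass tends to $0$ as $L\to\infty$. The convergence is uniform in the $a_j$, the $c_j$ and the laws of the $z_j$.*

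*Proof.* Absorbing an independent Gaussian summand into $c_j$, we may assume that $z_j=e^{L(w_{\alpha_j}-\eta)}y_j$ with $y_j$ standard. Let $x_1,\dots,x_d$ be the coordinates of the logarithm of the product in the basis (2.5). By the Baker–Campbell–Hausdorff formula they are polynomials in $z$ of ordinary degree at most $d$.

Give the coordinates of $z_j$ the weighted degree $w_{\alpha_j}$. A bracket whose $z$-entries have total weighted degree $r$ belongs to $\mathfrak f_r$. If it also contains some $c_j$ or $\log a_j$, it belongs to $\mathfrak f_{r+\min w}$. Therefore
$$x_i=R_i(z)+\text{terms of weighted degree less than }r_i,$$
where $R_i$ is homogeneous of weighted degree $r_i$ and does not depend on the $a_j$ and $c_j$.

The $R_i$ are the coordinates of $\log(\exp\bar z_1\cdots\exp\bar z_D)$ in the graded Lie algebra $\bigoplus_r\mathfrak f_r/\mathfrak f_{>r}$, where $\bar z_j$ is the class of $z_j$ in degree $w_{\alpha_j}$. The classes of the spaces $\mathfrak n_\alpha$ generate this algebra, because $e_i$ is a commutator of degree exactly $r_i$.

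We claim that $R=(R_1,\dots,R_d)$ has rank $d$ somewhere. Consider the product over the first $m$ repetitions of $\Phi$. Near a point of maximal rank, its image is a submanifold. If one more repetition does not raise the maximal rank, then the generating left-invariant fields are tangent to that submanifold. So are their brackets, and the rank is already $d$. Thus $d$ repetitions suffice.

Choose $d$ coordinates of $z$ for which the Jacobian determinant of $R$ is not identically zero. Let $\Delta(y)$ be the Jacobian determinant of $x$ with respect to the corresponding coordinates of $y$. Its part of highest weighted degree comes from $R$ alone. By (2.5), some coefficient of $\Delta$ has modulus at least $c\,e^{L(V(w)-d^2\eta)}$.

Consider a polynomial of degree at most $m$ in a fixed number of standard Gaussian variables, with a coefficient of modulus at least one. By [5], it lies in $[-\rho,\rho]$ with probability at most $C\rho^{1/m}$. Hence, with probability tending to one uniformly,
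$$|\Delta(y)|\ge e^{L(V(w)-d^2\eta-\eta/2)} .$$
Restrict to this event and condition on the remaining coordinates of $y$. By Bézout's theorem each point has at most $d^d$ nondegenerate preimages. The change of variables formula gives the required bound on the density for large $L$. ∎

We can now see where the constant (2.3) comes from.

**Theorem 2.4.** *For every $0<\theta<\kappa^2$ there is $T>0$ with the following property. For every $\varepsilon>0$ and all sufficiently large $L$, the law of $g_{TL^2}$ is a sum $a(x)\,dx+\beta$ of positive measures with*
$$\|a\|_\infty\le e^{-L},\qquad \beta(G)\le\tfrac12e^{-\theta T}.$$

*Proof.* The process $\tilde B_s=B_{L^2s}/L$ has the law of $B$. Put $C_1=3(d^2+1)$ and $C_2=C_1+2d^2$. Choose $\eta>0$ and $\theta'$ such that
$$\theta<\theta'<\kappa^2(1+C_2\eta)^{-2}.$$
Let $T=MS$, and divide $[0,T]$ into $M$ blocks of length $S$. The *type* of a block is the vector $\ell\in(\eta\mathbb Z)^\Phi$ determined by
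$$\ell_\alpha<\max_{\text{block}}\alpha(\tilde B)\le\ell_\alpha+\eta .$$
Call the path *good* if at least one of the following conditions holds:

(i) $\sum_\alpha d_\alpha\max_{[0,T]}\alpha(\tilde B)>1$;

(ii) some type $\ell$ with $V(\ell)\ge1+C_1\eta$ occurs in at least $D$ blocks.

If (i) fails, then by (2.4) the path stays in a fixed ball. All its types then belong to a finite set, whose cardinality $m$ does not depend on $M$ or $S$.

First we estimate the probability that the path is not good. In that case, in at least $M-Dm$ blocks the range $\mathcal R$ of the path satisfies $V(\mathcal R)\le1+(C_1+d^2)\eta$. By translation invariance of $V$, these events are independent for different blocks and have a common probability $p$.

On such an event, move the initial point of the block to $0$. Then $\mathcal R$ lies in a polytope $\Omega=\{\alpha<\ell'_\alpha\text{ for all }\alpha\neq0\}$ with $\ell'_\alpha\in\{\eta,2\eta,\dots\}$ and $V(\Omega)\le1+C_2\eta$. By (2.4), a finite family of such polytopes, independent of $S$, suffices. Each has $\lambda_1(\Omega)>\theta'$ by (2.3). So we can fix $S$ with $p\le e^{-\theta'S}$. We then fix $M$ so large that
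$$\mathbb P(\text{not good})\le M^{Dm}e^{-\theta'S(M-Dm)}\le\tfrac14e^{-\theta T}.$$

Now let $L\to\infty$ and put $t=TL^2$. The times $\tau_i/L^2$ form an independent Poisson process of rate $\varepsilon L^2$. Thus, outside an event of probability $o(1)$, the strict inequalities in (i) and in the definition of the types remain true when the maxima are taken over these times only. We may also assume that $\sup_{s\le t}|h_s|\le L^3$.

Condition on $h$ and $(\tau_i)$. In case (i), Theorem 2.2 shows that $n_t$ has density at most $e^{-L}$.

Suppose that (i) fails and that (ii) holds for a type $\ell$. There is $x\in\mathfrak a$ with $\alpha(x)\le\ell_\alpha+\eta$ for all $\alpha$, since any point visited in such a block has this property. Fix one such $x$ for each of the finitely many types, and put
$$w_\alpha=\ell_\alpha+2\eta-\alpha(x)>0.$$
Then $V(w)\ge V(\ell)$. Take $h_*\in H$ with $u(h_*)=Lx$ and $|h_*|\le CL$.

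In the $j$th block of type $\ell$, for $j\le D$, select a time $\tau_i$ with $\alpha_j(B_{\tau_i})>L\ell_{\alpha_j}$. Let $z_j$ be the $\mathfrak n_{\alpha_j}$-component of $\operatorname{Ad}(h_*^{-1}h_{\tau_i})v_i$. By (2.1), its covariance is at least $e^{2L(w_{\alpha_j}-3\eta)}I$ for large $L$.

Condition also on the other Gaussian components, and apply Proposition 2.3, with $3\eta$ in place of $\eta$, to $h_*^{-1}n_th_*$. Conjugation by $h_*$ preserves the Haar measure of $N$. Hence the conditional law of $n_t$ has density at most $e^{-L}$, apart from a mass $o(1)$.

Let $\beta$ collect all the exceptional parts. The remaining part gives a Borel set $A\subset G$ mass at most $e^{-L}\,\mathbb E\operatorname{vol}_N(Ah_t^{-1}\cap N)$. The image of $h_t$ in $G/N$ is Gaussian, with density at most $Ct^{-k/2}$. So this mass is at most $e^{-L}\operatorname{vol}_G(A)$ for large $L$. ∎

To pass from $G$ to $\Gamma$ we need a fact about cocycles. These are continuous maps $b$ from $G$ to the space of an orthogonal representation $\pi$, satisfying $b(gg')=b(g)+\pi(g)b(g')$. A cocycle is an *almost coboundary* if it is a locally uniform limit of maps $g\mapsto\xi-\pi(g)\xi$. We use Guichardet's theorem [11]: for a connected nilpotent Lie group and a representation without nonzero fixed vectors, every cocycle is an almost coboundary.

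**Proposition 2.5.** *If $b$ is a cocycle of $G$ in a representation without nonzero $G$-fixed vectors, then $b|_H$ is an almost coboundary.*

*Proof.* By the roots of $\mathfrak g$ we mean the diagonal entries of a complex triangularization of its adjoint representation. Let $Y\in\mathfrak g$ be such that no nonzero root vanishes at $Y$. By the mean ergodic theorem, the limit $\xi=\lim_{s\to\infty}b(\exp sY)/s$ exists and is fixed by $\exp\mathbb RY$. We show, for an arbitrary orthogonal representation, that $\xi$ is $G$-fixed. The proof is by induction on $\dim G$.

Let $\mathfrak u$ be a minimal ideal and $U=\exp\mathfrak u$. We may identify $\mathfrak u$ with $\mathbb R$ or $\mathbb C$, with $\mathfrak g$ acting through a root $\rho$. Let $n\in U$ and $x=\exp sY$. If $\operatorname{Re}\rho(Y)\ne0$, then $x^{-1}nx\to e$ as $s$ tends to one of $\pm\infty$. Since $\|\pi(n)\xi-\xi\|=\|\pi(x^{-1}nx)\xi-\xi\|$, we get $\pi(n)\xi=\xi$. If $\operatorname{Re}\rho(Y)=0$, then $x^{-1}nx$ stays bounded, and the same conclusion follows from
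$$\pi(n)b(x)-b(x)=\pi(x)b(x^{-1}nx)-b(n).$$

We may thus project onto the $U$-fixed vectors. Then $b\circ\exp$ is a $G$-equivariant linear map on $\mathfrak u$. Its image $W$ is zero or isomorphic to $\mathfrak u$. If $\xi$ has a nonzero component in $W$, then $\rho(Y)=0$, so $\rho=0$ and $G$ fixes $W$. The component of $b$ in $W^\perp$ is a cocycle of $G/U$, and the induction hypothesis applies to it.

Under the assumption of the proposition, therefore, $\xi=0$. The projection of $b|_H$ onto the $H$-fixed vectors is a homomorphism. For $Y\in\mathfrak h$ as above, its value at $\exp Y$ is the projection of $\xi$. Such $Y$ are dense in $\mathfrak h$, because the roots vanish on $\mathfrak n$ and $\mathfrak g=\mathfrak n+\mathfrak h$. So the homomorphism is zero, and Guichardet's theorem applies to the rest of $b|_H$. ∎

Let $\mathcal X$ be the convex set of nonnegative $\chi\in C_c^\infty(G)$ with $\sum_{\gamma\in\Gamma_0}\chi(\gamma^{-1}x)=1$ for all $x$. For $f\in\ell^2(\Gamma)$ put
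$$J_\chi f(x)=\sum_{\gamma\in\Gamma_0}\chi(\gamma^{-1}x)f(\gamma).$$

**Theorem 2.6.** *For every $\delta>0$ there are $\chi\in\mathcal X$, $\varepsilon>0$ and $C$ such that, for all $f\in\ell^2(\Gamma)$,*
$$\mathcal E_\varepsilon(J_\chi f)\le(1+\delta)\,\mathcal E(f),\qquad \big|\,\|J_\chi f\|-\|f\|\,\big|\le C\,\mathcal E(f)^{1/2}.$$

*Proof.* Since the support of $\mu$ generates $\Gamma$, we have $\sum_x|f(xy)-f(x)|^2\le C_y\mathcal E(f)$ for each $y\in\Gamma$. Let $\mathcal D$ be a relatively compact fundamental domain for $\Gamma_0$, and let $Z\in\mathfrak g$. On $\gamma\mathcal D$, both $J_\chi f-f(\gamma)$ and $ZJ_\chi f$ are combinations, with bounded coefficients, of finitely many differences $f(\gamma y)-f(\gamma)$.

It follows that $\|J_\chi f\|$ and $\|f\|$ are both within $C\mathcal E(f)^{1/2}$ of $\sqrt q\,\|f|_{\Gamma_0}\|$. It also follows that $\langle J_\chi f,(I-Q)J_\chi f\rangle\le C_\chi\mathcal E(f)$. As $\varepsilon$ can be chosen after $\chi$, it remains to find $\chi$ such that
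$$\frac12\sum_j\|Y_jJ_\chi f\|^2\le(1+\delta/2)\,\mathcal E(f)\quad\text{for all }f. \tag{2.9}$$

Let $\Psi$ be the set of kernels $\psi(x,y)=\|\Theta(x)-\Theta(y)\|^2$, with $\Theta$ a map from $\Gamma$ to a Hilbert space, which are invariant under left translation by $\Gamma_0$ and satisfy
$$\frac12\sum_{x\in\Gamma_0\backslash\Gamma}\sum_s\mu(s)\psi(x,xs)\le1 .$$
This set is convex, and compact for pointwise convergence. Put
$$\Theta_\chi(x)=\sum_{\gamma\in\Gamma_0}\chi(\gamma^{-1}x)\Theta(\gamma),\qquad I(\chi,\psi)=\frac12\sum_j\int_{\mathcal D}\|Y_j\Theta_\chi\|^2dx .$$
When $\sum c_\gamma=0$ we have $\|\sum c_\gamma\Theta(\gamma)\|^2=-\frac12\sum c_\gamma c_{\gamma'}\psi(\gamma,\gamma')$. So $I$ is linear and continuous in $\psi$. It is convex in $\chi$.

If $\mathcal E(f)=1$, the map $\Theta(x)=(f(\gamma x))_\gamma\in\ell^2(\Gamma_0)$ gives an element of $\Psi$ for which $I$ is the left side of (2.9). The minimax theorem [9] gives $\inf_\chi\max_\psi I=\max_\psi\inf_\chi I$. Hence it is enough to prove that $\inf_\chi I(\chi,\psi)\le1$ for each fixed $\psi\in\Psi$.

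We may assume that the closed affine span of $\Theta(\Gamma)$ is the whole Hilbert space $\mathcal H$. Then $\Gamma_0$ acts on $\mathcal H$ by affine isometries, and $\Theta$ is equivariant. Let $\Pi$ be the projection onto the fixed vectors of the linear part of this action. We have $\Pi\Theta(\gamma x)=\varphi(\gamma)+\Pi\Theta(x)$ for a homomorphism $\varphi$ with finite-dimensional range. It extends to $G$ by Proposition 2.1. Applying (2.2) and (2.6) to each coordinate gives
$$\frac q2\sum_j\|\varphi(Y_j)\|^2\le1. \tag{2.10}$$

Let $\mathcal K$ be the space of maps $G\to\mathcal H$ which are equivariant for the linear part and square integrable on $\mathcal D$. The group $G$ acts orthogonally on $\mathcal K$ by right translations. Its fixed vectors are the constants in $\Pi\mathcal H$. For $\chi\in\mathcal X$, the formula $b_\chi(g)=\pi(g)\Theta_\chi-\Theta_\chi$ defines a cocycle in $\mathcal K$.

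The function $\Pi\Theta_\chi-\varphi$ is $\Gamma_0$-invariant, so its mean over $\Gamma_0\backslash G$ does not change under right translation. Therefore the $G$-fixed component of $b_\chi(g)$ is the constant $\varphi(g)$. By Proposition 2.5, $b'=b_\chi-\varphi$ is an almost coboundary on $H$.

This means that the affine action $\xi\mapsto\pi(h)\xi+b'(h)$ of $H$ has points which are almost fixed by any given compact set. The nearest point projection onto the closed convex hull of the orbit $b'(H)$ is equivariant and does not increase distances. So we can take these points of the form $\int b'\,d\nu$, with $\nu$ a finitely supported probability on $H$. For $\chi_1=\pi(\nu)\chi\in\mathcal X$, this says that $b_{\chi_1}-\varphi$ is as small as we wish on the given compact subset of $H$.

Fix a probability $\omega$ on $H$ with a smooth compactly supported density, and let $\omega_j=\frac{d}{ds}\big|_{s=0}\delta_{\exp sY_j}*\omega$. For $\chi_2=\pi(\omega)\chi_1\in\mathcal X$ we have
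$$Y_j\Theta_{\chi_2}=\int b_{\chi_1}\,d\omega_j,\qquad \varphi(Y_j)=\int\varphi\,d\omega_j .$$
Thus $Y_j\Theta_{\chi_2}$ can be made arbitrarily close in $\mathcal K$ to the constant $\varphi(Y_j)$. Since $\mathcal D$ has volume $q$, (2.10) gives $\inf_\chi I(\chi,\psi)\le1$. ∎

The opposite estimate comes from confining the walk.

**Proposition 2.7.** *We have $\limsup_{v\to\infty}\Lambda(v)\log^2v\le\kappa^2$.*

*Proof.* Fix a bounded open convex set $\Omega\ni0$ and $\eta>0$. Let $X_i$ be the walk started at $e$. Write $X_i=\gamma_it_i$, where $\gamma_i\in\Gamma_0$ and $t_i$ lies in a fixed transversal containing $e$.

The process $u(\gamma_i)$ differs by a bounded amount from the martingale given by the minimizers in (2.2). The conditional law of the increments of that martingale is governed by the irreducible finite chain $\Gamma_0X_i$, whose stationary law is uniform. By the martingale invariance principle, $u(\gamma_{\lfloor L^2s\rfloor})/L$ converges in law to $B$. The same holds from any initial coset. The second moment condition shows that a step is longer than $\eta L$ with probability $o(L^{-2})$.

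Fix a small ball $O$ around $0$ whose closure lies in $\Omega$. Take $T$ large and then $L$ large. From any state with $u(\gamma)\in LO$, the following has probability at least $e^{-(\lambda_1(\Omega)+\eta)T}$: during $\lceil TL^2\rceil$ steps, $u(\gamma_i)$ stays in $L\Omega$ and ends in $LO$, and no step is longer than $\eta L$.

Let $n=\lceil L^4\rceil$. Let $S$ be the set of points visited up to time $n$ by paths from $e$ which keep $u(\gamma_i)$ in $L\Omega$ and have no step longer than $\eta L$. Let $P_S$ be the restriction of $P$ to $S$. By the Markov property,
$$|S|^{1/2}\|P_S\|^n\ge\mathbb P(X_0,\dots,X_n\in S)\ge c\,e^{-(\lambda_1(\Omega)+\eta)n/L^2}. \tag{2.11}$$

We now bound $|S|$. Subdivide the steps $\gamma_{i-1}^{-1}\gamma_i$ into generators of $\Gamma_0$. Each $\gamma_i$ which can occur is then the endpoint of a path of length at most $L^6$ in a Cayley graph of $\Gamma_0$, along which $\alpha\le L(\sup_\Omega\alpha+C_0\eta)$ for every $\alpha$. Here $C_0$ does not depend on $\eta$. Let $S_0$ be the set of these endpoints. For a small compact neighbourhood $U$ of $e$ in $G$ we have $|S|\le C\operatorname{vol}(S_0U)$.

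Write each generator, and each element of $U$, as $n'h'$, with $n'$ and $h'$ in fixed compact subsets of $N$ and $H$. As in (2.7), an element of $S_0U$ takes the form
$$\Big(\prod_{i\le m}h_{i-1}n'_ih_{i-1}^{-1}\Big)h_m,\qquad h_i=h'_1\cdots h'_i,\quad m\le L^6+1 .$$
Put $w_\alpha=\sup_\Omega\alpha+(C_0+1)\eta$. By (2.1), for large $L$ the logarithm of each factor of the product is $\sum_\alpha e^{Lw_\alpha}Z_\alpha$, with $Z_\alpha\in\mathfrak n_\alpha$ and $\|Z_\alpha\|\le1$.

The logarithm of the product is a sum of $O(m^d)$ brackets of these logarithms, with bounded coefficients. A commutator of degree $r$ has no $e_i$-coordinate unless $r\le r_i$. So the product lies in a box $\{|x_i|\le L^Ce^{Lr_i}\}$ in the coordinates (2.5). This remains true after multiplication by one more element of a fixed compact subset of $N$.

Since $H$ has polynomial growth, the possible values of $h_m$ are covered by $L^C$ right translates of a fixed compact set. That set lies in the product of a compact subset of $N$ and a compact piece of a section of $G\to G/N$. Hence $\operatorname{vol}(S_0U)\le L^Ce^{LV(w)}$. For large $L$ this gives
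$$\log|S|\le L\big(V(\Omega)+C\eta\big),$$
with $C$ independent of $\eta$.

The norm of $P_S$ is its largest eigenvalue. So (2.11) yields $\Lambda(|S|)\le1-\|P_S\|\le(\lambda_1(\Omega)+2\eta)L^{-2}$ for all large $L$. Let $\eta\to0$ and take the infimum over $\Omega$. ∎

We are ready for the main result.

**Theorem 2.8.** *Let $\Gamma$ be a virtually polycyclic group of exponential growth, and let $\mu$ be a symmetric probability measure with generating support and finite second moment. With $\kappa$ given by (2.3),*
$$\lim_{n\to\infty}\frac{\log p_{2n}}{(2n)^{1/3}}=-3\Big(\frac\kappa2\Big)^{2/3},\qquad \lim_{\lambda\downarrow0}\sqrt\lambda\,\log\mathcal N(\lambda)=-\kappa,\qquad \lim_{v\to\infty}\Lambda(v)\log^2v=\kappa^2 .$$

*Proof.* Fix $0<\theta<\kappa^2$ and $\delta\in(0,1)$. Take $J=J_\chi$ and $\varepsilon$ from Theorem 2.6, and $T$ from Theorem 2.4. For small $\lambda$ define $L$ by
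$$\frac{1+\delta}{1-\delta}\,\lambda=\frac\theta{L^2}.$$
Let $f$ be in the range of $E_\lambda$ and put $F=Jf$. For small $\lambda$ we have $\|F\|^2\ge(1-\delta)\|f\|^2$, and so $\mathcal E_\varepsilon(F)\le\theta L^{-2}\|F\|^2$. The spectral theorem and Jensen's inequality give
$$\langle F,\mathbb E\,\pi(g_{TL^2})F\rangle\ge e^{-\theta T}\|F\|^2 .$$
By Theorem 2.4, $\|\pi(a)Jf\|\ge\frac12e^{-\theta T}\|F\|\ge c\|f\|$, with $c$ independent of $\lambda$. In terms of the positive operator $K=J^*\pi(a)^*\pi(a)J$, this says that $c^2E_\lambda\le E_\lambda KE_\lambda$.

These operators commute with left translations by $\Gamma_0$. On such operators, $\operatorname{tr}K=\sum_{x\in\Gamma_0\backslash\Gamma}\langle K\delta_x,\delta_x\rangle$ is a positive trace. By Young's inequality and $\|a\|_2^2\le\|a\|_\infty$,
$$c^2q\,\mathcal N(\lambda)\le\operatorname{tr}K=\sum_{x\in\Gamma_0\backslash\Gamma}\|\pi(a)J\delta_x\|_2^2\le\|a\|_2^2\sum_{x\in\Gamma_0\backslash\Gamma}\|J\delta_x\|_1^2\le Ce^{-L}.$$
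Letting $\lambda\to0$, and then $\theta\to\kappa^2$ and $\delta\to0$, we obtain
$$\limsup_{\lambda\downarrow0}\sqrt\lambda\,\log\mathcal N(\lambda)\le-\kappa. \tag{2.12}$$

Next suppose that $\|f\|=1$, $|\operatorname{supp}f|\le v$ and $\mathcal E(f)\le(1-\delta)\lambda$. Then $\langle f,E_\lambda f\rangle\ge\delta$. Every matrix entry of $E_\lambda$ has modulus at most $\mathcal N(\lambda)$, so $\langle f,E_\lambda f\rangle\le\mathcal N(\lambda)\|f\|_1^2\le\mathcal N(\lambda)v$. Thus
$$\Lambda(v)<(1-\delta)\lambda\quad\Longrightarrow\quad\mathcal N(\lambda)\ge\delta/v .$$
Together with Proposition 2.7, this gives $\liminf\sqrt\lambda\log\mathcal N(\lambda)\ge-\kappa$. Together with (2.12), it gives $\liminf\Lambda(v)\log^2v\ge\kappa^2$. The second and third limits follow.

Finally, $p_n=\int(1-\lambda)^n\,d\mathcal N(\lambda)$. Since $p_{2n-1}\ge0$, the interval $(1,2]$ contributes no more than $[0,1]$ to $\int|1-\lambda|^{2n-1}d\mathcal N$. Therefore
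$$\sup_{0<\lambda<1}(1-\lambda)^{2n}\mathcal N(\lambda)\le p_{2n}\le2\int e^{-(2n-1)\lambda}\,d\mathcal N(\lambda).$$
We have $\min_{\lambda>0}(t\lambda+\kappa\lambda^{-1/2})=3(\kappa/2)^{2/3}t^{1/3}$. Laplace's method now gives the first limit. ∎

In the simplest cases the variational problem can be solved by hand. For $A\in GL_r(\mathbb Z)$, let $m(A)=\sum\log^+|\zeta|$, where $\zeta$ runs over the eigenvalues of $A$ with multiplicity. This is the logarithmic Mahler measure of the characteristic polynomial. For a group of the form $\Gamma'\rtimes\mathbb Z$, let $\sigma^2$ be the variance of the $\mathbb Z$-coordinate of one step.

**Corollary 2.9.** (a) *If $\Gamma=\mathbb Z^r\rtimes_A\mathbb Z$ and $m(A)>0$, then*
$$\log p_{2n}\sim-\tfrac32\big(\pi\sigma\,m(A)\big)^{2/3}(2n)^{1/3}.$$

(b) *If $\Gamma=\mathrm{Heis}_3(\mathbb Z)\rtimes\mathbb Z$, where the generator acts on the abelianization by a hyperbolic matrix $A\in SL_2(\mathbb Z)$, then*
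$$\log p_{2n}\sim-\tfrac32\big(2\pi\sigma\,m(A)\big)^{2/3}(2n)^{1/3}.$$

(c) *Let $\Gamma=\mathcal O\rtimes\mathcal O^\times$, where $\mathcal O$ is the ring of integers of a totally real number field of degree $r\ge2$. Let $\alpha_1,\dots,\alpha_r$ be the logarithms of the moduli of its real embeddings. Then $\kappa^2$ is the value of $\lambda_1$ on the simplex $\{\alpha_i<1/r,\ i=1,\dots,r\}$.*

*Proof.* In (a) and (b), $\mathfrak a$ is the line of the $\mathbb Z$-coordinate, and $\lambda_1((0,l))=\pi^2\sigma^2/(2l^2)$. In (a) the algebra $\mathfrak n$ is abelian, so $V((0,l))=l\,m(A)$. In (b) the expanding direction has degree $l\,m(A)$, the contracting direction has degree $0$, and their bracket has degree $l\,m(A)$. So $V((0,l))=2l\,m(A)$.

In (c) we have $V(\Omega)=\sum_i\sup_\Omega\alpha_i$ and $\sum_i\alpha_i=0$. Hence every $\Omega$ with $V(\Omega)=1$ lies in a translate of the given simplex, which itself has $V=1$. ∎

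**Remark 2.10.** The group in (b) is a central extension of $\mathbb Z^2\rtimes_A\mathbb Z$, and the two groups have the same nonzero weights with the same multiplicities. Their values of $\kappa$ nevertheless differ by a factor of two. So the bracket structure in the definition of $V$ cannot be omitted. Theorem 2.8 concerns the leading term of $\log p_{2n}$, and we do not obtain lower order terms.

### 2.1. Return probabilities in continuous time

Now let $G$ be any simply connected unimodular solvable Lie group of exponential growth. It need not contain a lattice. Let $X_1,\dots,X_m$ generate $\mathfrak g$, and let $p_t$ be the heat kernel of $\frac12\sum X_i^2$. Define $\kappa$ by (2.3), with $\sigma^2(\varphi)=\sum\varphi(X_i)^2$. Define $\mathcal N$ by $p_t(e)=\int e^{-t\lambda}d\mathcal N(\lambda)$. Define $\Lambda$ as before, using Haar measure and $\mathcal E(f)=\frac12\sum\|X_if\|^2$.

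**Theorem 2.11.** *We have $t^{-1/3}\log p_t(e)\to-3(\kappa/2)^{2/3}$ as $t\to\infty$. The second and third limits of Theorem 2.8 hold as well.*

*Proof.* Statements 2.2–2.5 do not involve the lattice.

In Theorem 2.6 take $J=\pi(\nu)$, where $\nu$ is a probability on $G$ with a smooth compactly supported density. The two elementary estimates at the start of that proof follow from $\|\pi(g)f-f\|\le C\mathcal E(f)^{1/2}$ for $g$ in a compact set. Let $\Psi$ consist of the functions $\psi=\|b\|^2$, where $b$ is a cocycle of $G$ with
$$\frac12\sum_i\sup_{s>0}s^{-2}\psi(\exp sX_i)\le1 .$$
This set is convex. It is compact for locally uniform convergence, by the subadditivity of $\sqrt\psi$ and Chow's theorem. Put $I(\nu,\psi)=\frac12\sum_j\|\int b\,d\nu_j\|^2$, where $\nu_j=\frac d{ds}|_{s=0}\,\delta_{\exp sY_j}*\nu$.

The $G$-fixed component $\varphi$ of $b$ satisfies $\frac12\sum\|\varphi(Y_j)\|^2=\frac12\sum\|\varphi(X_i)\|^2\le1$, which replaces (2.10). Proposition 2.5 applies directly to $b-\varphi$. The averaging over $H$ and the minimax argument are unchanged.

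In Proposition 2.7, the image of the diffusion under $u$ is exactly $B$. We require its oscillation on each unit time interval to be at most $\eta L$, which fails on a given interval with probability $o(L^{-2})$. Take for $S$ the open set of endpoints of chains of at most $L^6$ steps of Riemannian length less than one, along which $\alpha<L(\sup_\Omega\alpha+C_0\eta)$ for all $\alpha$. The same computation bounds $\operatorname{vol}S$. The left side of (2.11) becomes $\|p_1\|_2(\operatorname{vol}S)^{1/2}e^{-(n-1)\lambda_S}$, where $\lambda_S$ is the bottom of the Dirichlet spectrum of $S$.

In the proof of Theorem 2.8, use the trace on left-invariant operators for which $\operatorname{tr}(A^*A)$ is the squared $L^2$-norm of the convolution kernel of $A$. It gives $c^2\mathcal N(\lambda)\le\|a*\nu\|_2^2\le e^{-L}$. The kernel of $E_\lambda$ is again bounded by $\mathcal N(\lambda)$. The limits for $\mathcal N$ and $\Lambda$ follow as before, and Laplace's method gives the limit for $p_t(e)$. ∎
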